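# Large perimeter-minimizing planar $N$-clusters are polycrystals

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The honeycomb theorem of Hales [Ha] gives the leading term of the least perimeter needed to enclose $N$ unit areas. It does not describe the minimizers.

In this paper an *$N$-cluster* is a family $\mathcal E=\{\mathcal E(i)\}_{i=1}^N$ of disjoint bounded planar sets of finite perimeter, **each of unit area**. The chambers may be disconnected, and $\mathcal E(0)$ denotes the complement of their union. We set
$$
P(\mathcal E)=\frac12\sum_{i=0}^NP(\mathcal E(i)),\qquad c=12^{1/4},\qquad \mathscr D(\mathcal E)=P(\mathcal E)-cN ,
$$
and we call $\mathscr D$ the *deficit*. Let $\psi(N)$ be the least perimeter of an $N$-cluster. Heppes and Morgan [HM] showed that $\psi(N)-cN$ has order $\sqrt N$, with a coefficient between about $0.84$ and $1.95$. They also conjectured that large minimizers are asymptotically round; see [CMG] for numerical experiments.

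Both the outer shape and the inner arrangement of a minimizer are therefore decided at order $\sqrt N$. The following is known at this order.

- Caroccia [Car] proved that the perimeter of minimizers in a fixed domain is equidistributed, assuming that the chambers are connected or have controlled diameter. He asked whether energy estimates can give information on shapes.
- Caroccia and Maggi [CM] proved that the honeycomb is stable on a fixed torus, with a constant depending on the torus.
- Caroccia, DeMason and Maggi [CDM] proved that most chambers of a cluster with deficit $O(\sqrt N)$ are close to regular hexagons. They assume that the cells are simply connected and that cells with at most six sides are not too small.

None of these results compares the orientations of distant hexagons in a large cluster. In particular they leave open whether the lattice can bend gradually across it. To our knowledge it was also unknown whether $(\psi(N)-cN)/\sqrt N$ converges. We settle both questions with no assumption on the chambers.

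A regular hexagon has an angle $\theta$, defined modulo $\pi/3$. We call $e^{6i\theta}$ its *orientation*.

**Definition 1.1.** A *polycrystal* is a compactly supported function $u\in BV(\mathbb R^2;\mathbb C)$ with the following properties: $|u|\in\{0,1\}$ a.e., $\int|u|=1$, the measure $Du$ is concentrated on the jump set $J_u$, and
$$
\mathrm{RS}(u):=\int_{J_u}h(|u^+-u^-|)\,d\mathcal H^1<\infty,\qquad h(t):=t\Big(1+\log\frac2t\Big).
$$

The set $\{u\ne0\}$ is the global shape, and $u$ is the local orientation of the lattice. The set $J_u$ consists of the outer boundary and the grain boundaries. The function $h$ is the Read–Shockley law [RS].

**Definition 1.2.** A sequence of $N_j$-clusters $\mathcal E_j$, with $N_j\to\infty$, is *confined* if $\mathcal E_j\subset B_{K\sqrt{N_j}}$ for a fixed $K$. It *converges to* $u$ if it is confined and there are unit-area regular hexagons $H_{j,i}$, with angles $\theta_{j,i}$, such that
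$$
\frac1{N_j}\sum_i|\mathcal E_j(i)\Delta H_{j,i}|\to0,\qquad \sum_ie^{6i\theta_{j,i}}\,\mathbf 1_{\mathcal E_j(i)}\big(\sqrt{N_j}\,\cdot\big)\to u\quad\text{in }L^1(\mathbb R^2).
$$
The limit does not depend on the choice of the hexagons. We set
$$
\mathcal F(u):=\inf\Big\{\limsup_{N\to\infty}\frac{\mathscr D(\mathcal E_N)}{\sqrt N}\ :\ \mathcal E_N\to u\Big\},
$$
where $\mathcal E_N$ is an $N$-cluster for **every** large $N$.

**Theorem 1.3.** *There is a constant $\sigma$ such that*
$$
\psi(N)=12^{1/4}N+\sigma\sqrt N+o(\sqrt N).
$$
*Up to translations, every sequence of perimeter-minimizing $N$-clusters with $N\to\infty$ has a subsequence converging to a polycrystal $u$. Every such limit satisfies $\mathcal F(u)=\min\mathcal F=\sigma$.*

This follows from two results in which no minimality is assumed.

**Theorem 1.4.** *There is a universal constant $C$ with the following properties.*

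*(i) For every $N$-cluster there are unit-area regular hexagons $H_i$ with $\sum_i|\mathcal E(i)\Delta H_i|^2\le C\mathscr D(\mathcal E)$.*

*(ii) Every confined sequence with $\mathscr D(\mathcal E_j)=O(\sqrt{N_j})$ has a subsequence converging to a polycrystal $u$. Along this subsequence,*
$$
\mathrm{RS}(u)\le C\liminf_j\frac{\mathscr D(\mathcal E_j)}{\sqrt{N_j}}.
$$

**Theorem 1.5.** *The rescaled deficit $\mathscr D/\sqrt N$ $\Gamma$-converges to $\mathcal F$. That is, if $\mathcal E_j\to u$ along any sequence $N_j\to\infty$, then*
$$
\mathcal F(u)\le\liminf_j\frac{\mathscr D(\mathcal E_j)}{\sqrt{N_j}}.
$$
*Moreover $C^{-1}\mathrm{RS}(u)\le\mathcal F(u)\le C\,\mathrm{RS}(u)$ for every polycrystal $u$.*

**Remark 1.6.** Theorem 1.4(ii) is optimal, because by Theorem 1.5 every polycrystal is a limit of clusters with deficit $O(\sqrt N)$. The theorem also applies to minimizers in a fixed Lipschitz domain. After rescaling, these have deficit $O(\sqrt N)$ by [Car, Chapter 2].

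**Remark 1.7.** We do not decide whether the limit shape is a disk. Theorem 1.3 proves that limit shapes exist and that they minimize $\mathcal F$. It also excludes any continuous bending of the lattice.

**Remark 1.8.** Polycrystals have been derived from other energies. Lauteri and Luckhaus [LL] and Fortuna, Garroni and Spadaro [FGS] obtained the Read–Shockley law for a semi-discrete dislocation model; see also [MSZ]. Friedrich, Kreutz and Schmidt [FKS] treated sticky disks. These works are the model for Theorems 1.4 and 1.5, but we do not use their results. A cluster has no reference lattice, its areas are constrained exactly, and the components of a chamber may lie far apart.

### 1.1 Brief sketch of the proof

In Section 3 we use Hales's inequality to show that a cluster is a slightly strained honeycomb away from $O(\mathscr D)$ defects.

In Section 4 we estimate the gradient of $f(\theta)$, where $f$ oscillates with amplitude $1/s$. This gradient is controlled by the part of the deficit that lives at length scale $s$. Summing over $s$ rules out bending and produces the logarithm in $h$. The grouping of defects by scale is related to the ball construction of [Je, Sa]. The use of oscillating functions to detect pure jumps is in the spirit of [AM].

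In Section 5 we take one large cluster and build from it clusters of every much larger size, with almost the same rescaled deficit. We cut out squares that carry nearly all of its deficit, as in the blow-up method of [FM]. We copy all these squares the same number of times, so that disconnected chambers stay complete. We then sew the copies into perfect honeycombs.

Section 6 contains the proofs of Theorems 1.3 and 1.5.

## 2. Notation and useful tools

We write $a\lesssim b$ for $a\le Cb$ with $C$ universal. A unit-area regular hexagon has perimeter $2c$. We fix a tiling $\mathcal H$ by such hexagons, with angle $0$. A *honeycomb* is an image of $\mathcal H$ under a rigid motion. The empty family is regarded as a honeycomb of orientation $0$.

The function $h$ is increasing and concave on $[0,2]$. Hence $d(z,z'):=h(|z-z'|)$ is a metric on the closed unit disk, and $d(z,z')\ge|z-z'|$.

### 2.1 Hales's inequality

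Let $\gamma$ be a closed Lipschitz curve with length $L$ and signed area $A$, divided into $k\ge2$ arcs by marked points. Let $x_i$ be the signed area between the $i$-th arc and its chord. Let $X$ be the sum of the $x_i$, each truncated to $[-\frac12,\frac12]$. With $a_0=0.0505$, set
$$
\Delta(\gamma)=L+a_0(k-6)+cX-2c\min\{1,A\}.
$$

**Theorem 2.1** ([Ha], in the form of [CDM, Theorem A]). *If $A\ge2\pi/(\sqrt3k^2)$, then $\Delta(\gamma)\ge0$. Equality holds only for the unit-area regular hexagon marked at its six vertices.*

By Dido's inequality, the $i$-th arc has length at least $\sqrt{2\pi|x_i|}$. Since $\min\{|x|,\frac12\}\le\sqrt{|x|/2}$, every marked curve satisfies
$$
L+cX\ge\Big(1-\frac c{2\sqrt\pi}\Big)L\ge0.47\,L. \tag{2.1}
$$

We also use the stability of the hexagonal isoperimetric inequality [IN, CM]. If a hexagon $\Pi$ is close to a unit-area regular one, then its vertices lie within $C(P(\Pi)-2c\sqrt{|\Pi|})^{1/2}$ of those of a regular hexagon of area $|\Pi|$.

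### 2.2 Geometric rigidity

Let $U$ be a disk or an annulus of fixed shape and diameter $r$, and let $w\in H^1(U;\mathbb R^2)$. By [FJM] and the Poincaré inequality, there is a rigid motion $T$ with
$$
\int_U|\nabla w-\nabla T|^2+r^{-2}|w-T|^2\lesssim\int_U\operatorname{dist}^2(\nabla w,SO(2)). \tag{2.2}
$$

### 2.3 Networks

A cluster is a *network* if its boundary is a finite union of piecewise $C^1$ arcs meeting in threes. Closed curves without vertices are allowed.

Minimizers exist and are networks [Mag, Chapters 29–30]. Their boundary is connected [CDM, §1.3]: otherwise one could slide a component until it touches the rest, against the regularity theory.

Every cluster is a limit, in $L^1$ and in perimeter, of networks contained in a slightly larger ball. Indeed, polygonal partitions are dense [BCG]. One cuts small squares out of an approximating partition until all areas are at most $1$ and all vertices have degree three. One then restores the areas with small separate squares. So it is enough to prove our lower bounds for networks.

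### 2.4 Patchworks

A *patchwork* is a finite family of disjoint bounded sets $F$ of finite perimeter, with arbitrary areas. Its deficit is
$$
\sum_F\Big(\frac{P(F)}2-c|F|\Big)+\frac12P\Big(\bigcup F\Big). \tag{2.3}
$$
For a cluster this equals $\mathscr D$. We call the terms of the sum *charges*, and we call $P(\bigcup F)$ the *free boundary*. A unit-area regular hexagon has charge zero.

Merging sets does not increase (2.3), and removing a set $F$ increases it by at most $c|F|$. Hence a group of sets of total area $A\le1$ can be either removed, or completed to a chamber by a separate disk, at a cost
$$
\lesssim\min\{A,\sqrt{1-A}\}. \tag{2.4}
$$

## 3. A local version of the honeycomb theorem

The next lemma is close to the quantitative Hales inequality of [CDM] and to a lemma of [CM]. We need control of the marked points, and we need to allow areas larger than $1$.

**Lemma 3.1.** *There are $\kappa,c_0\in(0,1)$ with the following property. Suppose that $k\ge100$ or that $A\ge(1-\kappa)2\pi/(\sqrt3k^2)$. Then one of the following holds.*

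1. *$\Delta\ge c_0(1+L)$.*
2. *We have $k=6$, $L\le10$, $X=\sum x_i$ and*
$$
|A-1|+(L-2c)^2+\sum x_i^2\lesssim\Delta .
$$
*Moreover the marked points and the arcs lie within $C\sqrt\Delta$ of the vertices and the sides of a unit-area regular hexagon.*

*Proof.* If $k\ge100$ or $L\ge10$, the first alternative follows from (2.1).

The remaining curves, suitably parametrized, are precompact under uniform convergence up to translations. In the limit $A$ and the $x_i$ are continuous, and $L$ is lower semicontinuous. Fix a small neighborhood of the marked regular hexagons. By Theorem 2.1, if $\kappa$ and $c_0$ are small, then every curve violating the first alternative has $k=6$ and lies in this neighborhood.

For such a curve, let $\Pi$ be the hexagon spanned by the marked points, so that $|\Pi|=A-X$. Let $Y=L-P(\Pi)$. The shortest arc with chord $l$ and small secant area $x$ is circular and has length $l+(6+o(1))x^2/l^3$. Here $l$ is close to $c/3$, so $Y\ge24\sum x_i^2\ge4X^2$.

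For small $t$ we have $2c\sqrt{1+t}\ge2c+ct-t^2/2$. Taking $t=A-1-X$ gives
$$
\begin{aligned}
\Delta&\ge Y+\big(P(\Pi)-2c\sqrt{|\Pi|}\big)+c|A-1|-(A-1)^2-X^2\\
&\ge\tfrac34Y+\big(P(\Pi)-2c\sqrt{|\Pi|}\big)+|A-1|.
\end{aligned}
$$
The marked points are now controlled by the stability of the hexagonal inequality, and each arc lies within $C\sqrt Y$ of its chord. The other estimates follow at once. ∎

Let $\mathcal E$ be a network with boundary $\Gamma$, and let $M=\bigcup_{i\ge1}\mathcal E(i)$. A *piece* is a connected component of a chamber. The small universal constant $e_0$ below will be fixed in Section 4.

**Proposition 3.2.** *There are a trivalent subgraph $\Gamma'\subset\Gamma$ and a family of six-sided simply connected faces $B$ of $\Gamma'$, called* blocks. *Each block has a number $e_B\in[0,e_0]$, a* main piece *$F_B\subset B$, and a unit-area regular hexagon $H_B$ with center $z_B$ and angle $\theta_B$. These satisfy the following.*

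*(a) The vertices and the sides of $B$ lie within $Ce_B$ of those of $H_B$. Moreover*
$$
|P(B)-2c|\lesssim e_B,\qquad |B\setminus F_B|+1-|F_B|\lesssim e_B^2 .
$$

*(b) The secant areas of $B$ satisfy $|x_i(B)|\lesssim e_B$, and*
$$
\frac{P(B)}2-c|B|\ge-\frac c2\sum_ix_i(B)-Ce_B^2 .
$$

*(c) Let $O$ be the union of the closed blocks. Let $\Gamma^*$ be the part of $\Gamma$ that does not lie on a side common to two blocks. In each piece $G$ that is not a main piece choose a point $x_G$. Then the measure*
$$
\nu=\sum_Be_B^2\,\delta_{z_B}+\mathcal H^1\llcorner\Gamma^*+\mathbf 1_{O\Delta M}\,dx+\sum_G\sqrt{|G|}\,\delta_{x_G}
$$
*satisfies $\nu(\mathbb R^2)\lesssim\mathscr D(\mathcal E)$.*

*The constants in (a) and (b) do not depend on $e_0$.*

*Proof.* *Step one: removal of small faces.* We follow Hales's reduction, keeping track of the gain. Give each face $F$ of $\Gamma$ a *credit* $m_F$, equal to its area if $F$ is a piece and to $0$ otherwise. Then $\mathscr D(\mathcal E)$ is the length of the graph minus $c\sum m_F$. We repeat two operations, suppressing vertices of degree two after each.

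- If an edge has the same face on both sides, we delete it.
- If there is no such edge, we look for a bounded face whose outer boundary is *small*. This means that it has no vertex, or that it has $k<100$ vertices and encloses an area $A<(1-\kappa)2\pi/(\sqrt3k^2)$. We delete the longest edge of that curve. The merged face keeps the larger of the two credits, or credit $0$ if it is unbounded.

Consider the second operation. Let $l$ be the deleted length and let $m\le\min\{1,A\}$ be the lost credit. If the curve has no vertex, then $l\ge2\sqrt{\pi A}$, so $cm\le0.53\,l$. Otherwise $l\ge2\sqrt{\pi A}/k$, and $c^2=2\sqrt3$ gives $cm\le cA\le\sqrt{1-\kappa}\,l$. In both cases $\sqrt m\lesssim l$.

The process ends with a graph $\Gamma'$. Let $\mathscr D'$ be its length minus $c$ times its total credit. Then
$$
\mathcal H^1(\Gamma\setminus\Gamma')+\sum\sqrt{|G|}\lesssim\mathscr D(\mathcal E)-\mathscr D', \tag{3.1}
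$$
where the sum is over the pieces whose credit has been lost.

*Step two: summation.* Each component $K$ of $\Gamma'$ is trivalent and has no bridge, so its faces are bounded by simple closed curves. Let $\gamma_F$ be the outer boundary of a bounded face $F$ of $\Gamma'$, oriented counterclockwise. Let $\gamma_K$ be the outer boundary of $K$, oriented clockwise.

These curves traverse each edge once in each direction, so their terms $X$ add up to zero. Euler's formula gives $\sum_F(6-k_F)=\sum_K(6+k_K)$. Therefore
$$
2\mathscr D'=\sum_F\Big[\Delta(\gamma_F)+2c\big(\min\{1,A_F\}-m_F\big)\Big]+\sum_K\Big[L_K+cX_K+a_0(6+k_K)\Big]. \tag{3.2}
$$
Lemma 3.1 applies to every $\gamma_F$. Together with (2.1), it shows that all the brackets are nonnegative.

Set $e_F^2=\Delta(\gamma_F)+\min\{1,A_F\}-m_F$. Call $F$ a block if it has no holes, if $e_F\le e_0$, and if the second alternative of Lemma 3.1 holds. Its main piece is the piece whose area is $m_F$. Then (a) and (b) follow from Lemma 3.1.

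Any other bounded face either satisfies $e_F^2\gtrsim1+L_F$, or has $L_F\le10$ and contains a component $K$ as a hole. By (2.1) and (3.2), the faces that are not blocks have number and total perimeter $\lesssim\mathscr D'$. With (3.1), this bounds the first, second and fourth terms of $\nu$. The third is bounded by (a) and by $|G|\le\sqrt{|G|}$. ∎

*Proof of Theorem 1.4(i).* A chamber containing a main piece $F_B$ satisfies $|\mathcal E(i)\Delta H_B|\lesssim e_B$. In any other chamber $\sum\sqrt{|G|}\ge1$, so there are at most $C\mathscr D(\mathcal E)$ such chambers. ∎

## 4. Rigidity of the orientation

Let $S$ be the set of centers of the blocks that have a side in $\Gamma^*$, and let $\rho_0=\operatorname{dist}(\cdot,S)$. Then $\#S\lesssim\mathscr D:=\mathscr D(\mathcal E)$, and $\rho_0\le1$ on $\partial O$.

Near $U=O\cap\{\rho_0>10\}$ all faces of $\Gamma'$ are blocks, and three of them meet at each vertex. By Proposition 3.2(a), the straight hexagons spanned by their vertices tile $U$.

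Cut each of these hexagons into six triangles with vertex $z_B$. Map one hexagon onto a cell of $\mathcal H$, affinely on each triangle and preserving orientation. Continue the map across the sides. The continuation is consistent around each vertex, because $\mathcal H$ is also trivalent.

On every simply connected open subset of $U$ we obtain a Lipschitz map $w$, called a *chart*. It is unique up to composition with an element of the discrete group $\mathcal G$ of orientation-preserving symmetries of $\mathcal H$. On the straight hexagon of $B$, the matrix $\nabla w$ is within $Ce_B$ of a rotation by $-\theta_B$ modulo $\pi/3$. Hence the measure
$$
\lambda=\operatorname{dist}^2(\nabla w,SO(2))\,\mathbf 1_U\,dx
$$
is well defined. Its density is $\lesssim e_0^2$, and $\lambda(\mathbb R^2)\lesssim\mathscr D$.

Below, $\partial$ and $\bar\partial$ denote the complex derivatives.

**Proposition 4.1.** *There are numbers $m_s\ge0$, indexed by $s\in\{100,100^2,\dots\}$, with $\sum_sm_s\lesssim\mathscr D$ and with the following property. Let $f$ be a smooth $\pi/3$-periodic function with $s|f|+|f'|+|f''|/s\lesssim1$. Then $f_{\mathcal E}=\sum_Bf(\theta_B)\mathbf 1_B$ satisfies, in the sense of distributions,*
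$$
\bar\partial f_{\mathcal E}=\bar\partial p+\partial q+g,\qquad\|p\|_2^2+\|q\|_2^2\lesssim\mathscr D,\qquad\|g\|_1\lesssim m_s .
$$
*The functions $p,q,g$ are supported within distance $8s$ of $O$.*

*Proof.* *Step one: the defects seen at scale $s$.* Let $S_1=S$, and let $S_s$ be a maximal $s$-separated subset of $S_{s/100}$. Every point of $S$ lies within $1.02\,s$ of $S_s$.

Call $x\in S_s$ *isolated* if no other point of $S_s$ lies within $50s$ of it. Two points at distance at most $50s$ cannot both belong to $S_{100s}$. So the number of non-isolated points is $\lesssim\#S_s-\#S_{100s}$.

For isolated $x$, let $A_x=\{2s<|y-x|<8s\}$. These annuli are disjoint, and $0.9s\le\rho_0\le8s$ on them. Each one is either contained in $U$ or disjoint from $O$.

Call an isolated point *removable* if $\lambda(A_x)\le\varepsilon_1$, where $\varepsilon_1$ is a small universal constant. Let $Y$ be the set of the points of $S_s$ that are not removable, and define
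$$
m_s=\#Y+\int_{\{\rho_0\ge0.9s\}}\frac s{\rho_0}\,d\lambda .
$$
We have
$$
\#Y\lesssim\#S_s-\#S_{100s}+\lambda(\{0.9s\le\rho_0\le8s\}).
$$
Summing over $s$ gives $\sum_sm_s\lesssim\#S+\lambda(\mathbb R^2)\lesssim\mathscr D$.

*Step two: filling the removable defects.* Let $x$ be removable. If $A_x\cap O=\emptyset$, we remove $B_{2s}(x)$ from $O$.

Suppose instead that $A_x\subset U$. Continuing a chart once around $A_x$ composes it with some $\tau\in\mathcal G$. Apply (2.2) along a closed chain of boundedly many overlapping disks of radius $s$ in $A_x$. We find that $\tau$ moves every point of a disk of radius $s$ by at most $C\sqrt{\varepsilon_1}$. If $\varepsilon_1$ is small, this forces $\tau$ to be the identity.

So $w$ is single valued on $A_x$. Let $T$ be given by (2.2) on $A_x$. Replace $w$ by $\chi w+(1-\chi)T$, where $\chi=0$ on $B_{4s}(x)$, $\chi=1$ outside $B_{6s}(x)$, and $|\nabla\chi|\lesssim1/s$. Add $B_{4s}(x)$ to $O$.

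Let $O_s$ be the modified set, and let $\rho=\operatorname{dist}(\cdot,Y)\ge\rho_0$. Then $\partial O_s\subset\{\rho<2s\}$. On $O_s\cap\{\rho>2s\}$ we have charts $w_s$, and we denote their energy measure by $\lambda_s$.

For removable $x$ we have $\lambda_s(B_{8s}(x))\lesssim\lambda(A_x)$. Outside these disks $\lambda_s=\lambda$, and $\rho_0\ge0.9s$ wherever $\rho>2s$. Hence
$$
\lambda_s(\mathbb R^2)\lesssim\mathscr D,\qquad\int\frac s\rho\,d\lambda_s\lesssim m_s . \tag{4.1}
$$

*Step three: smoothing.* Take a Whitney cover of $O_s\cap\{\rho\ge3s\}$ by disks $W$ centered in this set. The radius $r_W$ is $1/100$ times the value of $\rho$ at the center, and the disks $10W$ have bounded overlap. Let $\chi_W$ be a subordinate partition of unity with $|\nabla^k\chi_W|\lesssim r_W^{-k}$ for $k=1,2$.

Let $T_W$ be given by (2.2) for $w_s$ on $10W$. When the chart is changed by an element of $\mathcal G$, we change $T_W$ by the same element. Then $\tilde w=\sum\chi_WT_W$ is again defined locally up to $\mathcal G$.

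Let $\Lambda_W$ be the sum of $\lambda_s(10W')$ over the disks $W'$ that meet $W$. Comparing neighboring rigid motions by means of (2.2), we get
$$
\operatorname{dist}(\nabla\tilde w,SO(2))+r_W|\nabla^2\tilde w|\lesssim\frac{\sqrt{\Lambda_W}}{r_W}\ \text{ on }W,\qquad\int_W|\nabla\tilde w-\nabla w_s|^2\lesssim\Lambda_W . \tag{4.2}
$$
Also $\Lambda_W\lesssim(e_0^2+\varepsilon_1)r_W^2$. We fix $e_0$ and $\varepsilon_1$ so small that $\operatorname{dist}(\nabla\tilde w,SO(2))\le1/10$.

*Step four: the identity.* Write $\alpha=\partial\tilde w=|\alpha|e^{-i\vartheta}$ and $\beta=\bar\partial\tilde w$. The quantities $|\alpha|$, $\beta/\alpha$ and $\vartheta$ modulo $\pi/3$ do not depend on the chart. Moreover $|\log|\alpha||+|\beta|\lesssim\operatorname{dist}(\nabla\tilde w,SO(2))$.

From $\bar\partial\alpha=\partial\beta$ we get $i\bar\partial\vartheta=\bar\partial\log|\alpha|-\partial\beta/\alpha$. Multiplying by $f'(\vartheta)$ gives
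$$
i\bar\partial f(\vartheta)=\bar\partial\big(f'(\vartheta)\log|\alpha|\big)-\partial\Big(f'(\vartheta)\frac\beta\alpha\Big)+g_0, \tag{4.3}
$$
where
$$
g_0=\beta\,\partial\Big(\frac{f'(\vartheta)}\alpha\Big)-\log|\alpha|\;\bar\partial\big(f'(\vartheta)\big).
$$
By (4.2) and (4.1),
$$
\int|g_0|\lesssim\sum_W\frac s{r_W}\Lambda_W\lesssim m_s .
$$
The two functions differentiated on the right of (4.3) have squared $L^2$ norm $\lesssim\sum\Lambda_W\lesssim\mathscr D$.

Let $\zeta$ be a Lipschitz cutoff, equal to $0$ on $\{\rho\le3s\}$ and to $1$ on $\{\rho\ge4s\}$, with $|\nabla\zeta|\lesssim1/s$. Multiply (4.3) by $\zeta\mathbf 1_{O_s}$ and move this factor inside the derivatives.

The extra terms are supported in at most $C\#Y$ disks $W$, each with $r_W$ comparable to $s$. On each such disk their integral is $\lesssim1+\sqrt{\Lambda_W}\lesssim1+\Lambda_W$. Their total is therefore $\lesssim m_s$. This proves the required decomposition for $v=\zeta f(\vartheta)\mathbf 1_{O_s}$.

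It remains to compare $v$ with $f_{\mathcal E}$. The $8s$-neighborhood of $S_s$ has area $\lesssim s^2\mathscr D$, and there $|v|+|f_{\mathcal E}|\lesssim1/s$. Elsewhere we use the second estimate in (4.2) and the bound on $f'$. We obtain $\|v-f_{\mathcal E}\|_2^2\lesssim\mathscr D$, and we absorb $v-f_{\mathcal E}$ into $p$. ∎

*Proof of Theorem 1.4(ii).* We may assume that the $\mathcal E_j$ are networks. Put $R_j=\sqrt{N_j}$ and
$$
u_j(x)=\sum_Be^{6i\theta_B}\mathbf 1_B(R_jx). \tag{4.4}
$$
By Proposition 3.2, $\mathcal E_j\to u$ if and only if $u_j\to u$ in $L^1$. Also $\int|u_j|\to1$.

Apply Proposition 4.1 with $s=100$ and $f=e^{6i\theta}/100$, and rescale. We get $\bar\partial u_j=\bar\partial p_j+\partial q_j+g_j$. Here $p_j,q_j\to0$ in $L^2$, and the $g_j$ are bounded in $L^1$ with uniformly bounded supports. Hence
$$
u_j=p_j+\mathcal Bq_j+\frac1{\pi z}*g_j ,
$$
where $\mathcal B$ is the Beurling transform, an isometry of $L^2$. The last term is precompact in $L^1_{\rm loc}$. So a subsequence converges in $L^1$ to some $u$ with $|u|\in\{0,1\}$ and $\int|u|=1$.

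Let $E=\liminf\mathscr D(\mathcal E_j)/R_j$ along this subsequence. Use Proposition 4.1 with $f=e^{\pm6i\theta}/100$, and then with $f=e^{\pm6is\theta}/s$. The two signs control both $\bar\partial$ and $\partial$. By lower semicontinuity and Fatou's lemma,
$$
|Du|(\mathbb R^2)+\sum_s\frac1s|D(u^s)|(\mathbb R^2)\lesssim E . \tag{4.5}
$$

On the range of $u$, the map $z^s/s$ agrees with a $C^1$ map whose differential is an isometry at every point of that range. By the chain rule [AFP, Theorem 3.96], the diffuse parts of $D(u^s/s)$ and $Du$ have the same mass. The series in (4.5) converges, so this mass is zero.

Finally, if $|u^+-u^-|\le1/s$, then $|(u^+)^s-(u^-)^s|/s\gtrsim|u^+-u^-|$. The number of such $s$ is at least $\log_{100}(1/|u^+-u^-|)-1$. Thus (4.5) gives $\mathrm{RS}(u)\lesssim E$. ∎

## 5. Construction of a competitor

We first build a wall of dislocations, in the manner of [RS]. Hamiltonian flows keep all the areas exactly equal to $1$.

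**Lemma 5.1.** *Let $\ell$ be large, and let $\mathcal H^\pm$ be honeycombs with orientations $u^\pm\in S^1\cup\{0\}$. There is a locally finite family of disjoint unit-area cells, of diameter at most $2$ and perimeter at most $C$, that agrees with $\mathcal H^\pm$ in $\{\pm x_2>\ell\}$.*

*Over any interval $I$ of the $x_1$-axis with $|I|\ge\ell$, the absolute values of the charges and the free boundary add up to at most*
$$
C\big(d(u^+,u^-)+h(1/\ell)\big)|I| .
$$

*Proof.* Suppose that $|u^+-u^-|$ is bounded below by a universal constant, or that both honeycombs are empty. Then we keep the cells of $\mathcal H^\pm$ contained in $\{\pm x_2>0\}$.

Otherwise let $\theta$ be the small relative angle. Put $t=\min\{\ell,1/(2|\theta|)\}$, which is large.

*Step one: the path.* Fix a point $a$ with $|a_2|\le t/3$. A rigid motion of angle $\theta$ is the time-one map of a field $V(z)=\xi+i\theta(z-a)$. For the motions that take $\mathcal H^-$ onto $\mathcal H^+$, the vector $\xi$ runs through a translated lattice of covering radius less than $1$.

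Choose $\xi$ within distance $1$ of $(20,\pm4)$, with the sign pointing toward the axis. Write $V=\nabla^\perp K$ with $K(a)=0$. Follow the streamline from $a$ to the point $b$ with $b_1=a_1+t$.

The direction of the streamline changes by at most $1/36$, so $|b_2|\le t/3$. Also $K(b)=0$. Repeating the construction, forward and in the same way backward, gives a polygonal path with slopes less than $1/3$.

*Step two: the cells near one edge.* Use orthonormal coordinates $(x,y)$ in which $a=(0,0)$ and $b=(t',0)$. Let $r=\operatorname{dist}(\cdot,\{a,b\})$. For $0<x<t'$ set
$$
\chi=\chi_0\Big(\frac{10t'y}{x(t'-x)}\Big),
$$
where $\chi_0$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. So $\chi$ passes from $0$ to $1$ inside a thin lens with tips $a$ and $b$.

Near the lens we have $|K|\lesssim r$, $|\nabla K|\lesssim1$ and $|\nabla^2K|\lesssim1/t$. Hence $|\nabla^k(\chi K)|\lesssim r^{1-k}$ for $k=1,2,3$.

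Let $\varphi$ be the time-one map of $\nabla^\perp(\chi K)$. It is defined near the lens, outside disks of a large universal radius $C'$ about the tips. It preserves area and moves points by at most $C$. Moreover
$$
|\nabla\varphi-\mathrm{Id}|\lesssim1/r,\qquad|\nabla^2\varphi|\lesssim1/r^2 .
$$
At distance more than $C$ below the lens, $\varphi$ is the identity. At distance more than $C$ above it, $\varphi$ maps $\mathcal H^-$ onto $\mathcal H^+$.

Near each lens we use the cells of $\varphi(\mathcal H^-)$. Elsewhere we use $\mathcal H^-$ below the path and $\mathcal H^+$ above it. We discard the cells that meet the disks about the tips. For $C'$ large, the modifications along different lenses do not interact.

*Step three: the cost.* Let $\mathrm{Id}+A$ be the gradient of $\varphi$ at the center of a cell. Its determinant is $1$, so $\operatorname{tr}A=O(|A|^2)$. The unit tangents $\tau$ of the six sides satisfy $\sum\tau\otimes\tau=3\,\mathrm{Id}$. Therefore the first-order change of the perimeter is a multiple of $\operatorname{tr}A$, and the charge of the image cell is $O(r^{-2})$.

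Each edge of the path thus costs $O(\log t)$, including the free boundary near its ends. We conclude because $(\log t)/t\lesssim d(u^+,u^-)+h(1/\ell)$. ∎

Let $u$ be a polycrystal, and set $\omega=d(u^+,u^-)\,\mathcal H^1\llcorner J_u$. Almost every one-dimensional section of $u$ is a pure jump function, and $h$ is subadditive. Hence, for every Borel set $A$ and every vector $y$,
$$
\int_Ad\big(u(x+y),u(x)\big)\,dx\le|y|\,\omega\big(A+[0,y]\big). \tag{5.1}
$$
Averaging (5.1), we find for every square $Q$ of side $r$ a constant $v\in S^1\cup\{0\}$ with
$$
\int_Qd(u,v)\lesssim r\,\omega(Q). \tag{5.2}
$$

**Proposition 5.2.** *Let $u$ be a polycrystal and let $\mathcal E_j\to u$. Then there is a sequence $\mathcal E'_N\to u$, defined for all large $N$, such that*
$$
\limsup_{N\to\infty}\frac{\mathscr D(\mathcal E'_N)}{\sqrt N}\le\liminf_{j\to\infty}\frac{\mathscr D(\mathcal E_j)}{\sqrt{N_j}} .
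$$

*Proof.* If the right side is infinite, this follows from Corollary 5.3 below, whose proof does not use the sequence $\mathcal E_j$. So we may assume that the $\mathcal E_j$ are networks and that the right side is a finite limit.

Let $u_j$ be as in (4.4), and let $\nu_j$ be the measure of Proposition 3.2. Passing to a subsequence, we may assume that $\sum_j\|u_j-u\|_1<\infty$. We may also assume that the measures $A\mapsto\nu_j(R_jA)/R_j$ converge weakly to a finite measure $\bar\nu$.

Put $\mu=\bar\nu+\omega$ and fix $\varepsilon>0$. In this proof, constants may depend on $\mu(\mathbb R^2)$.

*Step one: choice of the squares.* Call a square $Q$ *admissible* if the following hold:

- $\mu(\partial Q)=0$;
- $\mathcal H^1$-a.e. point of $\partial Q$ is a Lebesgue point of $u$;
- $u_j\to u$ in $L^1(\partial Q)$.

For any center and direction, almost every side length is admissible.

We claim that $\mu$-a.e. $x$ is the center of arbitrarily small admissible squares $Q$ for which there is a function $v$ with
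$$
\int_{\partial Q}d(u,v)\,d\mathcal H^1+\int_Q|u-v|\le\varepsilon\,\mu(Q). \tag{5.3}
$$
Here $v$ takes values in $S^1\cup\{0\}$ and is constant on each side of a midline of $Q$.

Let $J'$ be the set of jump points at which $\liminf_{r\to0}\omega(B_r)/r>0$. Then $\omega(\mathbb R^2\setminus J')=0$. At $x\in J'$, take the midline tangent to $J_u$ and let $v=u^\pm(x)$ on its two sides. The mean of $d(u,v)$ over the square $Q_r$ of side $r$ tends to zero. So (5.3) follows by Fubini's theorem.

At $\mu$-a.e. $x\notin J'$, take squares parallel to the axes. Then $\omega(Q_r)/\mu(Q_r)\to0$. Moreover $\mu(Q_{2r})\le5\mu(Q_r)$ along a sequence $r\to0$. Apply (5.2) in $Q_{2r}$ and choose a side length in $(r,2r)$ by Fubini's theorem. This gives (5.3) with $v$ constant, and proves the claim.

By Morse's covering theorem [AFP, Theorem 5.51], we can choose finitely many disjoint closed squares $Q_i$, of sides $r_i\le\varepsilon$, with functions $v_i$ satisfying (5.3), such that
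$$
\mu\Big(\mathbb R^2\setminus\bigcup Q_i\Big)\le\varepsilon .
$$

*Step two: a polygonal polycrystal.* Take a randomly translated square grid of small mesh. Define $u'=v_i$ on $Q_i$. Outside the squares $Q_i$, let $u'$ be the value of $u$ at the center of the grid cell.

Let the mesh tend to zero. By (5.1), the expected RS-energy on the grid edges is eventually $\lesssim\varepsilon$. By the Lebesgue point property and (5.3), the same holds on the boundaries $\partial Q_i$. We can therefore fix a grid for which
$$
\|u'-u\|_1+\int_{J_{u'}\setminus\text{midlines}}d(u'^+,u'^-)\,d\mathcal H^1\lesssim\varepsilon . \tag{5.4}
$$
The function $u'$ is constant on finitely many polygons and vanishes outside them.

Let $\Lambda$ be the total length of the edges of these polygons, including the sides and midlines of the $Q_i$. Choose $\varepsilon'\in(0,1)$ and a large $\ell$ with $\Lambda(\varepsilon'+h(1/\ell))\le\varepsilon$.

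We will then choose a small $\eta>0$, next a large $j$, and finally let a new scale $R'$ tend to infinity. Write $\mathcal E=\mathcal E_j$, $R=R_j$ and $\nu=\nu_j$. The symbol $o(R)$ refers to $j\to\infty$.

*Step three: the mosaic.* Dilate the polygons of $u'$ by $R'$. Let
$$
n=\Big\lfloor\frac{R'}{(1+\varepsilon')R}\Big\rfloor .
$$
Along the midline of each $R'Q_i$, place $n$ translates of $RQ_i$, centered on it and separated by equal gaps. We call them *windows*.

Fill each polygon, outside the windows, with a honeycomb of orientation $u'$. Along every edge that is not on the boundary of a window, insert the wall of Lemma 5.1. Around every vertex, discard the cells in a disk large enough to keep different walls apart.

The gaps on a midline have total length at most $r_i(\varepsilon'R'+2R)$. The cost of each vertex is independent of $R$ and $R'$, and there are $O(n)$ vertices. By (5.4), these walls and vertices contribute at most $C\varepsilon R'$ to (2.3), once $j$ and then $R'$ are large.

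*Step four: filling a window.* We work in $Q=RQ_i$ and translate the result to each of its $n$ windows. The *depth* of a point of $Q$ is its distance from $\partial Q$. Let $Q^{\rm in}$ be the set of points of depth greater than $\ell+7$.

We *retain* the following pieces of $\mathcal E$:

- the pieces inside blocks with $z_B\in Q^{\rm in}$, which we call retained blocks;
- the pieces outside all blocks that are contained in $Q^{\rm in}$.

Let the *rim* be the $(\ell+20)$-neighborhood of $\bigcup\partial(RQ_i)$. Let $Z$ be the union of the rim and the complement of $\bigcup RQ_i$. By admissibility and the choice of the squares,
$$
\nu(\text{rim})=o(R),\qquad\nu(Z)\le\varepsilon R+o(R). \tag{5.5}
$$

Divide $\partial Q$ into segments $I$ of length between $\ell^3$ and $2\ell^3$. Include the corners and the ends of the midline among the division points. Call $I$ *good* if its $(\ell+20)$-neighborhood has $\nu$-measure less than $\eta$. By (5.5), only $o(R)$ segments are not good. Along those we place no new cells within distance $\ell+10$.

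Let $I$ be good. Then $\partial O$ does not meet the $(\ell+18)$-neighborhood of $I$. If this neighborhood misses $O$, let $\mathcal H_I$ be the empty honeycomb.

Otherwise the neighborhood is covered by blocks with $e_B\le\sqrt\eta$. Their number is bounded in terms of $\ell$, and adjacent blocks share a side. So there is a honeycomb $\mathcal H_I$ such that the boundary of each of these blocks $B$ is $o_\eta(1)$-close to that of a cell $H'_B$ of $\mathcal H_I$. Here $o_\eta(1)$ tends to zero as $\eta\to0$, for fixed $\ell$.

By Fubini's theorem, there is a line parallel to $I$, at a depth $y\in(\ell+3,\ell+4)$, that meets $\bigcup(B\Delta H'_B)$ in a set of length $o_\eta(1)$. For each of these blocks that is not retained, let $B^\circ$ coincide with $B$ on the inner side of the line and with $H'_B$ on the outer side. These sets leave no gaps among themselves or with the retained blocks.

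Let $B^{\circ\circ}$ be obtained by the opposite choice. Then
$$
P(B^\circ)+P(B^{\circ\circ})\le P(B)+2c+o_\eta(1)\le4c+o_\eta(1).
$$
Lower semicontinuity gives $P(B^{\circ\circ})\ge2c-o_\eta(1)$. Hence $P(B^\circ)\le2c+o_\eta(1)$.

Also $|B^\circ|=1+o_\eta(1)$, and $B^\circ$ contains a disk of radius $1/3$. We give it area exactly $1$ by removing a small disk or by adding a separate one. This costs $o_\eta(1)$.

In both cases we continue outward with the wall of Lemma 5.1 between $\mathcal H_I$ and the honeycomb outside the window. Finally, we discard the new cells within distance $10\ell$ of each division point, at a cost $\lesssim\ell^2$ per point.

On a good segment, the orientation of $\mathcal H_I$ is within $o_\eta(1)$ of $u_j(\cdot/R)$. Since $u_j\to u$ in $L^1(\partial Q_i)$, the cost of the walls is controlled by (5.3).

Call a *generation* a choice of one window for each $i$, so that the windows split into $n$ generations. In one generation, the new cells and the free boundary created in this step cost at most
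$$
CR\Big(\sum_i\int_{\partial Q_i}d(u,v_i)\,d\mathcal H^1+\Lambda\big(h(1/\ell)+\ell^{-1}+o_\eta(1)\big)\Big)+o(R)\le C\varepsilon R+o(R), \tag{5.6}
$$
provided $\eta$ is small.

*Step five: the cost of the retained pieces.* Distribute the deficit of $\mathcal E$ by means of the signed measure
$$
\mathfrak m=\sum_B\Big(\frac{P(B)}2-c|B|\Big)\delta_{z_B}+\Big(\mathcal H^1\llcorner\Gamma-\frac12\sum_B\mathcal H^1\llcorner\partial B\Big)+c(\mathbf 1_O-\mathbf 1_M)\,dx .
$$
Its total mass is $\mathscr D(\mathcal E)$. The second and third terms are bounded in absolute value by $C\nu$.

We first bound the total size of the non-main pieces that are not retained:
$$
\sum_{G\text{ not retained}}\sqrt{|G|}\lesssim\nu(Z). \tag{5.7}
$$
If $G$ lies in a block or has diameter at most $1$, then $x_G\in Z$. Otherwise $\partial G\subset\Gamma^*$, and $\partial G\cap Z$ has length $\gtrsim1\ge\sqrt{|G|}$. Each edge bounds at most two pieces, so (5.7) follows.

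Let $Q^*$ be the union of the sets $Q^{\rm in}$ over all $i$. In (2.3), every edge is counted with total weight at most one. Consider a side between a retained block and a block that is not retained. One half of it is counted in $\mathfrak m(Q^*)$. The other half is already counted in (5.6), either in the charge of $B^\circ$ or as free boundary.

All other edges of retained pieces are counted fully in $\mathfrak m(Q^*)$, up to an error $C\nu(\text{rim})$. The area lost in $Q^*$ is controlled by (5.7). So in one generation the retained pieces, with the rest of the free boundary, contribute at most
$$
\mathfrak m(Q^*)+C\nu(Z).
$$

Next, sum Proposition 3.2(b) over the blocks centered outside $Q^*$. The secant areas cancel, except on two kinds of sides.

- Sides in $\Gamma^*$ contribute $O(\nu(Z))$.
- Sides shared with a retained block contribute at most $C\sum e_B$, summed over $O(\Lambda R)$ blocks of the rim. By the Cauchy–Schwarz inequality and (5.5), this is $o(R)$.

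Thus $\mathfrak m(\mathbb R^2\setminus Q^*)\ge-C\nu(Z)-o(R)$. The contribution of the retained pieces in one generation is therefore at most
$$
\mathscr D(\mathcal E)+C\varepsilon R+o(R). \tag{5.8}
$$

*Step six: restoring the chambers.* In each generation, group together the retained pieces that come from the same chamber of $\mathcal E$. They may lie in different windows. Let $A$ be the area of such a group.

If the chamber has lost a main piece $F_B$, then $A\le1-|F_B|\lesssim e_B^2$, and $z_B\in Z$. Otherwise $\sqrt{1-A}\le\sum\sqrt{|G|}$, summed over its lost pieces.

By (2.4) and (5.7), all the groups of a generation can be removed or completed at a total cost $\lesssim\nu(Z)$. The added disks occupy a region of area $O(nR^2)=o(R'^2)$, which we place next to the mosaic.

We now have a cluster with unit-area chambers. Since $nR\le R'$, Step three, (5.6) and (5.8) show that its deficit is at most
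$$
R'\Big(\frac{\mathscr D(\mathcal E_j)}{R_j}+C\varepsilon\Big)
$$
for a fixed large $j$ and all large $R'$. It has $R'^2\big(\int|u'|+o(1)\big)$ chambers. All but $o(R'^2)$ of them are regular hexagons with the orientation prescribed by $u'$.

Given a large $N$, take $R'=(1-C_1\varepsilon)\sqrt N$. By (5.4), for a suitable $C_1$ the number of missing chambers lies between $0$ and $C\varepsilon N$. We add them as a separate round portion of honeycomb, at a cost $\lesssim\sqrt{\varepsilon N}$.

The resulting $N$-clusters are confined, with a constant $K$ independent of $\varepsilon$. Letting $\varepsilon\to0$ and taking a diagonal sequence completes the proof. ∎

**Corollary 5.3.** *Every polycrystal satisfies $\mathcal F(u)\lesssim\mathrm{RS}(u)$.*

*Proof.* Perform Steps two and three of the previous proof with no squares $Q_i$. By (5.1), we can choose the sampled function with $\|u'-u\|_1\le\varepsilon$ and $\mathrm{RS}(u')\lesssim\mathrm{RS}(u)$. By Lemma 5.1, the mosaic has deficit at most $CR'(\mathrm{RS}(u)+\varepsilon)$ for large $R'$. Adjust the number of chambers as at the end of Step six, and take a diagonal sequence. ∎

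## 6. Proof of Theorems 1.5 and 1.3

*Proof of Theorem 1.5.* Let $\mathcal E_j\to u$. We may assume that $\liminf\mathscr D(\mathcal E_j)/\sqrt{N_j}$ is finite. Then $u$ is a polycrystal by Theorem 1.4, and Proposition 5.2 gives the first inequality.

The bound $\mathrm{RS}\lesssim\mathcal F$ follows from Theorem 1.4(ii). The opposite bound is Corollary 5.3. ∎

*Proof of Theorem 1.3.* Let $\mathcal E_N$ be perimeter minimizing, so that $\mathscr D(\mathcal E_N)\lesssim\sqrt N$. The boundary of the unbounded face of $\partial\mathcal E_N$ is contained in $\Gamma^*$. By Proposition 3.2, it has length $\lesssim\sqrt N$.

Since $\partial\mathcal E_N$ is connected, the cluster has diameter $\lesssim\sqrt N$. So the sequence is confined after translations. By Theorem 1.4, every subsequence has a further subsequence converging to a polycrystal.

Start from a subsequence along which $\mathscr D(\mathcal E_N)/\sqrt N$ tends to its lower limit, and let $u$ be a limit polycrystal. Minimality, the definition of $\mathcal F$ and Theorem 1.5 give
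$$
\limsup_{N\to\infty}\frac{\psi(N)-cN}{\sqrt N}\le\inf\mathcal F\le\mathcal F(u)\le\liminf_{N\to\infty}\frac{\psi(N)-cN}{\sqrt N}.
$$
Hence the limit $\sigma$ exists and equals $\min\mathcal F$. If $u$ is any other limit of minimizers, then Theorem 1.5 gives $\mathcal F(u)\le\sigma$. ∎

## 7. Final remarks

Three questions remain open here.

The first is the global shape. The conjecture of Heppes and Morgan holds if every minimizer of $\mathcal F$ is supported on a disk, and it fails if none is. Deciding this seems to require numerical values for the energies of the outer boundary and of the grain boundaries. Our estimates do not provide them.

The second is the number of grains. Definition 1.1 allows infinitely many grain boundaries of small angle, possibly dense. We have not shown that a minimizer has only finitely many.

The third is whether $\mathcal F$ is the integral over $J_u$ of a function of $(u^+,u^-)$ and the normal. Our argument allows a chamber to have components on distant parts of $J_u$, so it does not give such a formula.

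## References

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of bounded variation and free discontinuity problems*, Oxford University Press, 2000.

[AM] G. Alberti, C. Mantegazza, A note on the theory of SBV functions, *Boll. Un. Mat. Ital. B* 11 (1997).

[BCG] A. Braides, S. Conti, A. Garroni, Density of polyhedral partitions, *Calc. Var. Partial Differential Equations* 56 (2017).

[Car] M. Caroccia, *On the isoperimetric properties of planar $N$-clusters*, Ph.D. thesis, arXiv:1601.07116.

[CDM] M. Caroccia, K. DeMason, F. Maggi, On the emergence of almost-honeycomb structures in low-energy planar clusters, arXiv:2501.05373.

[CM] M. Caroccia, F. Maggi, A sharp quantitative version of Hales' isoperimetric honeycomb theorem, *J. Math. Pures Appl.* 106 (2016).

[CMG] S. J. Cox, F. Morgan, F. Graner, Are large perimeter-minimizing two-dimensional clusters of equal-area bubbles hexagonal or circular?, *Proc. R. Soc. A* 469 (2013).

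[FGS] M. Fortuna, A. Garroni, E. Spadaro, On the Read–Shockley energy for grain boundaries in 2D polycrystals, *Comm. Pure Appl. Math.* 78 (2025).

[FJM] G. Friesecke, R. D. James, S. Müller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, *Comm. Pure Appl. Math.* 55 (2002).

[FKS] M. Friedrich, L. Kreutz, B. Schmidt, Emergence of rigid polycrystals from atomistic systems with Heitmann–Radin sticky disk energy, *Arch. Ration. Mech. Anal.* 240 (2021).

[FM] I. Fonseca, S. Müller, Quasi-convex integrands and lower semicontinuity in $L^1$, *SIAM J. Math. Anal.* 23 (1992).

[Ha] T. C. Hales, The honeycomb conjecture, *Discrete Comput. Geom.* 25 (2001).

[HM] A. Heppes, F. Morgan, Planar clusters and perimeter bounds, *Phil. Mag.* 85 (2005).

[IN] E. Indrei, L. Nurbekyan, On the stability of the polygonal isoperimetric inequality, *Adv. Math.* 276 (2015).

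[Je] R. L. Jerrard, Lower bounds for generalized Ginzburg–Landau functionals, *SIAM J. Math. Anal.* 30 (1999).

[LL] G. Lauteri, S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.

[Mag] F. Maggi, *Sets of finite perimeter and geometric variational problems*, Cambridge University Press, 2012.

[MSZ] S. Müller, L. Scardia, C. I. Zeppieri, Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity, *Indiana Univ. Math. J.* 63 (2014).

[RS] W. T. Read, W. Shockley, Dislocation models of crystal grain boundaries, *Phys. Rev.* 78 (1950).

[Sa] E. Sandier, Lower bounds for the energy of unit vector fields and applications, *J. Funct. Anal.* 152 (1998).
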